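# ON THE SYZYGIES OF DIAGRAMMATIC MINORS AND PFAFFIANS

Claude

*Autonomous unpublished manuscript*

**Abstract.** The relations that an orthogonal or symplectic group imposes on chord diagrams are spanned by diagrammatic minors or Pfaffians, in every odd characteristic. We prove that their higher syzygies depend on the characteristic at all but finitely many primes. Fix an order of minors of a generic or symmetric matrix, or an order greater than 4 of Pfaffians. Then for every prime $p$ above an explicit bound, the Betti numbers of the corresponding ideal in characteristic $p$ differ from those in characteristic zero once the matrix is large. As an application, we prove Jonsson's conjecture that every odd prime is a torsion prime in the homology of the matching complexes, and the analogous statement for chessboard complexes.

*2020 Mathematics Subject Classification:* Primary 13D02, 20G05; Secondary 05E45, 15A72, 20C30.

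## Introduction

The Brauer algebra acts on the span of the chord diagrams on $f$ points. When its parameter is $t$ or $-2t$, this module maps onto the invariants of $O(t)$ or $Sp(2t)$ in the $f$-th tensor power of the standard representation $V$. In characteristic zero the kernel is the radical of the module. Gavarini [Ga] studied radicals by writing such kernels as spans of *diagrammatic minors* and *Pfaffians*, and examined how much of the picture survives in characteristic $p$. The spanning sets survive, because the Second Fundamental Theorem is characteristic free [DP].

The next question concerns the relations among minors, the relations among those, and so on. In characteristic zero these syzygies were determined by Lascoux [La] and by Józefiak, Pragacz and Weyman [JPW]. Their answer can fail in small characteristic. Hashimoto [Ha] found a failure for generic minors at $p=3$, Kurano [Ku] for Pfaffians at $p=2$, and J. Andersen [An] for symmetric minors at $p=5$.

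For parameter $1$, the syzygies are the homology of the matching complex $\mathsf M_n$ (see [RR]). Bouc [Bo] found 3-torsion in this homology, and Shareshian and Wachs [SW] showed that 3-torsion is widespread. Jonsson [Jo] detected torsion of orders $5,7,11,13$ for $n=14,23,47,62$, largely by computer, and conjectured that the pattern continues for all odd primes. As far as I know, no prime larger than $13$ was known to affect the Betti numbers of any of these ideals, nor was it known whether infinitely many primes do.

We show that almost every prime does. Let $I$ be the ideal of relations among the vector invariants of $GL(V)$, $O(V)$ or $Sp(V)$, excluding only $Sp(2)$. Theorem 5.5 says:

> *For every odd prime $p\ge\dim V+2$, the Betti numbers of $I$ in characteristic $p$ differ from those in characteristic zero as soon as the number of vectors is large.*

The difference already occurs among chord diagrams. For $O(1)$ we also locate it, and obtain Jonsson's conjecture (Theorem 6.1):

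> *For every odd prime $p$, the group $\widetilde H_d(\mathsf M_n;\mathbb Z)$ has an element of order $p$, where $n=\frac{p^2+6p+1}{4}$ and $d=\frac{(p-1)(p+5)}{8}-1$.*

The proof has three steps. First we express the syzygies through the cohomology of a Weyl module for a second classical group. Next we cut out a direct summand with finite cohomology, using a projective module for the symmetric group. Finally a sum formula writes the Euler characteristic of this summand as a sum of terms $\pm1$, and we show that the number of terms is odd. No computer calculation is needed.

The method says nothing about $p=2$, about primes below the stated bound, or about $Sp(2)$.

## §1 Chord diagrams and determinantal ideals

**1.1 Conventions.** Throughout, $p$ is an odd prime and $\mathcal O=\mathbb Z_p$. We write $\nu$ for the $p$-adic valuation and $\ell$ for the length of a finite $\mathcal O$-module. Rings, modules and group schemes are over $\mathcal O$ unless stated otherwise.

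**1.2 The three families.** Fix $t,n\ge1$. Let $A=\mathcal O[x_{ij}]$ be the ring generated by the entries of an $n\times n$ matrix, and $I\subset A$ an ideal, of one of the following kinds. The number $w$ is used from §3 on.

| case | $\operatorname{rank}V$ | matrix | generators of $I$ | $w$ |
|---|---|---|---|---|
| (O) | $t$ | symmetric | minors of order $t+1$ | $t/2$ |
| (Sp) | $2t$ | alternating | Pfaffians of order $2t+2$ | $t+1$ |
| (GL) | $t$ | generic | minors of order $t+1$ | $(t+1)/2$ |

Put $R=A/I$. Send $x_{ij}$ to the pairing of the $i$-th and $j$-th vectors of $V$, or of the $i$-th vector and the $j$-th covector in case (GL). By [DP], this embeds $R$ in a polynomial ring. In particular $R$ is free over $\mathcal O$.

**1.3 The complex $K_n$.** Grade $A$ by the number of occurrences of each index. In case (GL), count row and column indices separately. For a set $S$ of indices, let $A_S,I_S,R_S$ be the components in which each index of $S$ occurs once and no other index occurs.

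The monomials in $A_S$ are the chord diagrams on $S$. In cases (O) and (Sp), $A_S$ is therefore the chord diagram module of the Brauer algebra, and $I_S$ is the span of the diagrammatic minors or Pfaffians of [Ga].

Let $A_1$ be the span of the variables. The Koszul complex $\Lambda^\bullet(A_1)\otimes R$ computes $\operatorname{Tor}^A(R,\mathcal O)$. We denote by $K_n$ its *multilinear part*, in which every index occurs exactly once.

**Lemma 1.4.** *If $H_i(K_n)$ has nonzero torsion, then for every matrix size at least $n$ the $i$-th and $(i+1)$-th Betti numbers of $R$ are larger in characteristic $p$ than in characteristic zero.*

*Proof.* For any such size, $K_n$ is a multigraded summand of the Koszul complex. That complex consists of free $\mathcal O$-modules, so the universal coefficient theorem applies. $\square$

**1.5 The case $t=1$.** The faces of the *matching complex* $\mathsf M_n$ are the sets of disjoint edges of the complete graph on $n$ vertices. The *chessboard complex* $\mathsf M_{n,n}$ is defined in the same way from the complete bipartite graph.

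In case (O) with $t=1$, we have $R_S=\mathcal O$ whenever $|S|$ is even. So for even $n$ the complex $K_n$ is the augmented chain complex of $\mathsf M_n$, graded by the number of edges, and
$$H_i(K_n)=\widetilde H_{i-1}(\mathsf M_n;\mathbb Z)\otimes\mathcal O .$$
For odd $n$ we *define* $K_n$ to be this chain complex, and call this *the odd case*. Likewise, case (GL) with $t=1$ gives the chain complex of $\mathsf M_{n,n}$.

## §2 The complex $K_n$ and Weyl modules

**2.1 A second group.** In the three cases, let $G$ be the split group $\mathrm{Spin}_{2n}$, $\mathrm{Sp}_{2n}$ or $\mathrm{GL}_{2n}$, with Weyl group $W$ and dot action $y\cdot\xi=y(\xi+\rho)-\rho$. Let $B$ be the Borel subgroup of the negative roots.

Let $Q=LU\supset B$ be the parabolic subgroup whose abelian unipotent radical $U$ has the roots $-(e_i+e_j)$. In case (GL), take instead the roots $-(e_i-e_{n+j})$, with $i,j\le n$. Put $\mathfrak u=\operatorname{Lie}U$.

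The Levi subgroup $L$ is, respectively, a double cover of $\mathrm{GL}_n$, the group $\mathrm{GL}_n$, or $\mathrm{GL}_n\times\mathrm{GL}_n$. Let $E$ be the natural module of the first factor. In case (GL), let $\bar E$ be the dual of the natural module of the second. Define a character of $L$ by
$$\mu_0=(\tfrac t2,\dots,\tfrac t2),\qquad(t,\dots,t),\qquad(t^n,0^n),$$
respectively. Put $\mu=\mu_0$, except that $\mu=\mu_0-e_n$ in the odd case. Let $M$ be the Weyl module of highest weight $\mu$, and let $N=M^*$.

The module $N\otimes\mu_0$ is polynomial in $E$ (and $\bar E$). We use the word "multilinear" for weight spaces after this twist.

**Lemma 2.2.** *$K_n$ is isomorphic to the multilinear part of the Koszul complex $\Lambda^\bullet\mathfrak u\otimes M$.*

*Proof.* Consider the exterior algebra on the coordinates of $n$ vectors of $V$, together with $n$ covectors in case (GL). Over $\mathbb Q_p$ it is a module for $\operatorname{Lie}G$, by skew Howe duality [Ho]. The element $1$ is a highest weight vector of weight $\mu_0$. The root vectors of $\mathfrak u$ act by multiplication by the invariant pairings $\omega_{ij}$.

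Outside the odd case, it follows that $M=\operatorname{Dist}(U)\cdot1$. No divided power occurs in a multilinear weight. So the component $M_S$ is the span of the products of the $\omega_{ij}$ over the chord diagrams on $S$. By §1.2, $R_S$ has the same description inside the symmetric algebra.

The components indexed by $S$ in the symmetric and exterior algebras are both tensor products with one factor for each element of $S$. Identify them, and multiply each term of the Koszul complex by the sign of the permutation formed by its indices, read from left to right. This respects the defining relations of both complexes and commutes with the differentials.

In the odd case, $M$ is the odd part of the exterior algebra, a half-spin module. The same map gives the result. $\square$

**2.3 Standard facts.** We use the following results; see [Ja, II.4, II.5, II.8 and Appendices A, B]. For a weight $\xi$, put
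$$C(\xi)=H^*(B,N\otimes\xi).$$
Put $\operatorname{sg}(\xi)=\det y$ if $\xi=y\cdot\mu$ with $y\in W$, and $\operatorname{sg}(\xi)=0$ if $\xi\notin W\cdot\mu$.

1. Higher induction of a dominant weight vanishes, both for $G$ and for $L$ (Kempf). For dominant $\xi\ne\mu$ we have $C(\xi)=\operatorname{Ext}^*_G(M,H^0(\xi))=0$. Also $C(\xi)=0$ if $\langle\xi+\rho,\alpha^\vee\rangle=0$ for a simple root $\alpha$.
2. $C(\xi)$ is finitely generated. By Bott's theorem it is finite if $\xi\notin W\cdot\mu$. By the character formula for derived induction,
$$\sum_i(-1)^i\dim H^i(B,N\otimes\xi\otimes\mathbb F_p)=\operatorname{sg}(\xi)\quad\text{for every }\xi.$$
3. Let $\alpha$ be simple, with minimal parabolic $P_\alpha$, and let $d=\langle\xi+\rho,\alpha^\vee\rangle\ge1$. Derived induction from $B$ to $P_\alpha$ is concentrated in degree $0$ for $\xi$ and in degree $1$ for $s_\alpha\cdot\xi$. There is an injection $R^1\mathrm{ind}(s_\alpha\cdot\xi)\to\mathrm{ind}(\xi)$. Its cokernel has length $\nu\binom{d-1}{j}$ in weight $\xi-j\alpha$, for $0\le j<d$.
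4. If $Y$ is a polynomial $\mathrm{GL}_n$-lattice of degree $n$, then $\operatorname{Hom}(E^{\otimes n},Y)$ is its multilinear weight space, and $\operatorname{Ext}^{>0}(E^{\otimes n},Y)=0$. Direct summands of $E^{\otimes n}$ have Weyl filtrations.

When $\xi\notin W\cdot\mu$, we set $\tau(\xi)=\sum_i(-1)^i\ell\big(H^i(B,N\otimes\xi)\big)$.

**2.4 Test modules.** A *test module* is a direct summand $T$ of $E^{\otimes n}$, or of $E^{\otimes n}\otimes\bar E^{\otimes n}$ in case (GL). Write its character as $\sum m_\lambda s_\lambda$, and call the $\lambda$ with $m_\lambda>0$ its *constituents*. In case (GL) a constituent is a pair $(\lambda,\bar\lambda)$. Put
$$D(T)=\operatorname{Hom}_L\big(T,\,(\Lambda^\bullet\mathfrak u\otimes M)^*\otimes\mu_0\big).$$
By Lemma 2.2 and §2.3(4), $D(T)$ is a direct summand of the dual complex of $K_n$.

To a constituent we attach the weight $\eta_\lambda=\mu_0+(-\lambda_n,\dots,-\lambda_1)$. In case (GL) the weight is $\mu_0+(-\lambda_n,\dots,-\lambda_1,\bar\lambda_1,\dots,\bar\lambda_n)$.

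**Proposition 2.5.** *If $\eta_\lambda\notin W\cdot\mu$ for every constituent, then $H^*(D(T))$ is finite, and*
$$\sum_i(-1)^i\ell\big(H^i(D(T))\big)=\sum_\lambda m_\lambda\,\tau(\eta_\lambda).$$

*Proof.* The Hochschild complex computing $H^*(U,N)$ is the graded dual of the bar complex of $\operatorname{Dist}(U)$ with coefficients in $M$. There are $L$-equivariant maps
$$\Lambda^\bullet\mathfrak u\otimes M\longrightarrow\operatorname{Bar}(\operatorname{Sym}\mathfrak u,M)\longrightarrow\operatorname{Bar}(\operatorname{Dist}U,M).$$
The first is a quasi-isomorphism. The second is an isomorphism in multilinear weights.

After twisting by $\mu_0$, the Hochschild complex consists of polynomial modules. The kernel of the double cover in case (O) is diagonalizable and does not affect Ext groups. So §2.3(4) and the Hochschild–Serre spectral sequence give
$$H^*(D(T))\cong\operatorname{Ext}^*_Q(T\otimes\mu_0^{-1},N).$$

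Now filter $T$ by Weyl modules. The dual of the Weyl module of $\lambda$, twisted by $\mu_0$, is induced from the $L$-dominant weight $\eta_\lambda$. By Kempf vanishing for $L$, its contribution is $C(\eta_\lambda)$. These contributions are finite, and Euler characteristics add. $\square$

## §3 A sum formula for the torsion

The following is a case of the sum formulas of Andersen and Kulkarni [AK]. We include the short proof.

**Proposition 3.1.** *For $\eta\notin W\cdot\mu$,*
$$\tau(\eta)=\sum_{\beta>0}\ \sum_{0<j<-\langle\eta+\rho,\beta^\vee\rangle}\nu(j)\,\operatorname{sg}(\eta+j\beta).$$

*Proof.* Call the right side $\sigma(\eta)$. We use induction on the number of positive roots $\beta$ with $\langle\eta+\rho,\beta^\vee\rangle<0$. If there are none, both sides vanish by §2.3(1).

Otherwise choose a simple root $\alpha$ with $\langle\eta+\rho,\alpha^\vee\rangle=-d<0$. Put $\xi=s_\alpha\cdot\eta$ and $\epsilon_j=\operatorname{sg}(\xi-j\alpha)$. Then $\epsilon_{d-j}=-\epsilon_j$, and §2.3(2),(3) give
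$$\tau(\xi)+\tau(\eta)=\sum_{0<j<d}\nu\tbinom{d-1}{j}\epsilon_j=\frac12\sum_{0<j<d}\big(\nu(d-j)-\nu(j)\big)\epsilon_j=\sum_{0<j<d}\nu(j)\operatorname{sg}(\eta+j\alpha).$$
The last sum is the contribution of $\alpha$ to $\sigma(\eta)$. Since $s_\alpha$ permutes the other positive roots, their contribution is $-\sigma(\xi)$. By induction $\sigma(\xi)=\tau(\xi)$, and the result follows. $\square$

**3.2 Beads and links.** A *position* is an element of $w+\mathbb Z$. The *beads* of a partition $\lambda$ are the positions
$$x_i=\lambda_i-i+1-w\qquad(i\ge1),$$
and the other positions are *holes*. The interval $(-w,w)$ is the *window*.

The coordinates of $\eta_\lambda+\rho$ are $-x_n,\dots,-x_1$. In case (GL) they are, up to a common constant, $-x_n,\dots,-x_1,\bar x_1,\dots,\bar x_n$. Call a sequence of beads *balanced* if its weight lies in $W\cdot\mu$. This means the following.

* In case (Sp), the numbers $|x_i|$ are $w,w+1,w+2,\dots$, each taken once.
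* In case (O), the same holds and the number of positive beads is even. In the odd case this number is odd instead.
* In case (GL), the numbers $-x_i$ and $\bar x_j$ together take each position outside the window once, and no position inside it.

A *link* is an operation of one of the following two kinds whose result is balanced. Here $j$ is a positive multiple of $p$.

* Replace two beads $x,y$ with $x+y>j$ by $x-j,\ y-j$. In case (GL), one bead is taken from each partition.
* In case (Sp) only, replace one bead $x>j$ by $x-2j$.

Beads with index $i>n$ are too low to take part. Thus links correspond exactly to the nonzero terms of Proposition 3.1, and each contributes $\pm\nu(j)$.

**Corollary 3.3.** *Suppose that no constituent of a test module $T$ is balanced, and that all links of constituents have $j=p$. If the total number of links, counted with the multiplicities $m_\lambda$, is odd, then $H^*(D(T))$ is finite and nonzero. In particular $H_*(K_n)$ has nonzero torsion.*

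*Proof.* By Propositions 2.5 and 3.1, the Euler characteristic is a sum of an odd number of terms $\pm1$. $\square$

## §4 Test modules on the abacus

**4.1 Cores.** A *runner* is a residue class of positions modulo $p$. A $p$-core $\kappa$ is a partition whose beads on each runner are all the positions up to some *top*. For distinct tops $q,q'$ we define partitions by moving beads of $\kappa$:

| partition | moves |
|---|---|
| $\langle q\rangle$ | $q\to q+p$ |
| $\langle q,q'\rangle$ | $q\to q+p$ and $q'\to q'+p$ |
| $[q]$ | $q\to q+2p$ |
| $\langle q,q\rangle$ | $q-p\to q+p$ |

We identify partitions with Schur functions. For each runner there is an operator which sends a partition to the sum of all partitions obtained by moving a bead from a position $x$ on that runner to a hole at $x+1$. These are the $i$-induction operators.

A $p$-core is the character of a projective module for the symmetric group, and $i$-induction preserves projectivity [JK, Ch. 6]. Hence any product of these operators, applied to a core, gives the character of a test module.

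**4.2 The operator $F$.** Fix two consecutive tops $v<u$ of $\kappa$. Let $v^-$ be the next top below $v$, and $u^+$ the next top above $u$, with the values $-\infty$ and $+\infty$ if they do not exist. Call a runner *high* if its top is at least $u$, and *low* otherwise.

Let $F$ be a product in which each of the $p$ operators occurs once. Each runner then gives one bead and receives one bead. Order the factors so that high runners give first and low runners receive first. This is possible because these conditions define an acyclic orientation of a $p$-cycle.

**Lemma 4.3.** *We have $F\kappa=\langle u\rangle+\langle v\rangle$. Moreover, $F\langle v\rangle$ is the sum of the following terms:*

* *(a) $[v]+\langle u,v\rangle$ if $u>v+p$;*
* *(b) $\langle v,v\rangle$ if $v^-<v-p$, and $\langle v,v^-\rangle$ otherwise;*
* *(c) $[v^-]$ if $v-p<v^-<u-p$; $\ \langle u,u\rangle$ if $v^-<u-p<v$; $\ \langle u,v^-\rangle$ if $u-p<v^-$.*

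*Similarly, $F\langle u\rangle$ is the sum of the following terms:*

* *(a′) $\langle u,u\rangle+\langle u,v\rangle$ if $u>v+p$;*
* *(b′) $[u]$ if $u^+>u+p$, and $\langle u,u^+\rangle$ otherwise;*
* *(c′) $\langle u^+,u^+\rangle$ if $v+p<u^+<u+p$; $\ [v]$ if $u<v+p<u^+$; $\ \langle u^+,v\rangle$ if $u^+<v+p$.*

*Proof.* A term of $F\lambda$ is a choice of one move $x\to x+1$ from each runner. Its legality can be checked runner by runner. Call a position *blocked* if it is a hole of $\lambda$ on a high runner, or a bead of $\lambda$ on a low runner.

On a given runner, the positions filled and vacated may coincide. This is legal exactly when that position is not blocked. If they differ, we speak of a *jump*. A jump is legal exactly when it fills a hole of $\lambda$ and vacates a bead of $\lambda$.

A term is thus a closed path of $p$ unit steps. It climbs through unblocked positions, and at each jump it arrives at a hole and restarts from a bead on the same runner. The displacements of the jumping beads add up to $p$.

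*The core.* All displacements are positive, so there is just one jump, $q\to q+p$. The interval $(q,q+p)$ contains a blocked position on the runner of $u$ if $q>u$, and on the runner of $v$ if $q<v$. It contains none if $q=u$ or $q=v$. This gives $F\kappa$.

*The partition $\langle v\rangle$, with one jump.* The blocked positions are as for $\kappa$, except that $v$ is replaced by $v+p$. Tops above $u$ or below $v^-$ cannot jump, for the reason just given. There remain four possibilities.

* The jumps from $u$ and from $v+p$ are legal exactly when $u>v+p$.
* The jump from $v-p$ is legal exactly when $v^-<v-p$.
* The jump from $v^-$ is legal exactly when $v^->v-p$.

These give (a) and (b).

*The partition $\langle v\rangle$, with several jumps.* One displacement is negative, and it must be $v+p\to v$. So the path starts at $v+p$ and ends at $v$, and the other displacements add up to $2p$.

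Suppose there is one other jump. It goes from a bead $y\in(v-p,v)$ to the hole $y+2p$, and the intervals $(y,v)$ and $(v+p,y+2p)$ contain no blocked position. On a low runner this forces $y=v^-$, and is legal exactly when $v-p<v^-<u-p$. On a high runner it forces $y=u-p$, and is legal exactly when $v^-<u-p<v$.

Suppose there are two other jumps. Both start at tops. The path reaches its first jump above $v+p$, so that jump is on a high runner and must be $u\to u+p$. It restarts below $v$ after its second jump, so that one must be $v^-\to v^-+p$. This path exists exactly when $u<v^-+p$. This proves (c).

*The partition $\langle u\rangle$.* Reflect the positions and exchange beads with holes. This reverses the order of the tops, exchanges high with low, and exchanges $[q]$ with $\langle q,q\rangle$. It turns (a)–(c) into (a′)–(c′). $\square$

## §5 Torsion in the syzygies

**5.1 Admissible cores.** We first treat (O) and (Sp), assuming $w<p/2$. A runner is *marked* if it meets the window. If $w\notin\mathbb Z$, the runner of $p/2$ is *central*. The other runners are *free*. They come in pairs under negation, and there is at least one pair, since the runner of $w$ is free.

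Call a core *admissible* if its tops are as follows:

* on the marked runner through $a\in(-w,w)$, the top is $a-p$;
* on the central runner, the top is $-p/2$;
* on each pair of free runners, the tops are $q$ and $-q-p$, for some $q\ge w$.

We call these numbers $q$ the *upper* tops, and the numbers $-q-p$ the *lower* tops.

The beads of an admissible core arise from those of the empty partition by changes of sign. Adding $p$ to an upper top changes the number of positive beads by one. Hence there are infinitely many balanced admissible cores.

Fix one of them, $\kappa$, and let $n=|\kappa|+2p$. Let $u$ be its smallest upper top. The next top below it is
$$v=-p/2\quad\text{if }w\notin\mathbb Z,\qquad\qquad v=w-1-p\quad\text{if }w\in\mathbb Z.$$
The top $v^-$ is marked or lower, so $v^-<u-p$. Therefore $\langle u,v^-\rangle$ does not occur in Lemma 4.3. All the other constituents of $F^2\kappa$ appear in the next table.

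**Lemma 5.2.** *Let $q\ne q'$ be upper tops, and let $a>0$ be a position in the window. The numbers of links are as follows, and every link has $j=p$.*

| partition | (O) | (Sp) |
|---|---|---|
| $[q]$ and $[a-p]$ | 0 | 1 |
| $[-p/2]$ | 0 | does not occur |
| $\langle q,q\rangle$ | 1 | 2 |
| $\langle q,q'\rangle$ and $\langle q,v\rangle$ | 1 | 1 |
| $\langle v,v\rangle$, $\langle v,v^-\rangle$, $[-q-p]$ and $[-p]$ | 0 | 0 |

*None of these partitions is balanced, except $[-p]$ in case (Sp).*

*Proof.* All balanced sequences have the same value of $\sum_{i\le n}x_i^2$, and a link strictly lowers this sum. For any top $b$, passing from $\kappa$ to $\langle b\rangle$, $[b]$ or $\langle b,b\rangle$ changes the sum by
$$p(2b+p),\qquad 4p(b+p),\qquad 4pb,$$
respectively. So the change is positive in the first four rows. In the last row it is negative, except for $[-p]$, where it is zero. The partition $[-p]$ differs from $\kappa$ by one change of sign, so it is not balanced in case (O). This proves the final assertion and the last row.

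Consider $\langle q,q'\rangle$, or $\langle q,v\rangle$ with $v$ marked. There are two surplus absolute values and two missing ones. They form two pairs, in different residue classes modulo $p$ up to sign. A link must repair each pair with one bead. Since $2q\not\equiv0\pmod p$, the only link is the one that undoes both moves.

In each remaining partition, one absolute value $X$ occurs twice and one value $Y<X$ is missing. A link must move a bead $x=\pm X$. If it also moves a bead $y$, then
$$\{|x-j|,\,|y-j|\}=\{|y|,\,Y\}.$$
The solution $y=j-x$ is excluded by $x+y>j$. So $x=X$, and every link is of one of the following types:

* (A) $|X-j|=Y$, and the second bead is $j/2$;
* (B) $|X-2j|=Y$, and the second bead is $X-j$;
* (C) $|X-2j|=Y$, and there is no second bead; this is possible in case (Sp) only.

For $\langle q,-p/2\rangle$ we have $X=q+p$ and $Y=q$, and $p/2$ is a bead. There is exactly one link, of type (A).

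The other partitions arise by moving a single bead from $X-2p$ to $X$, so $Y=|X-2p|$. Type (A) would require a bead at $p$ or, for $[-p/2]$, a bead at $p/2$. Neither is present. Types (B) and (C) force $j=p$. Type (B) requires a bead at $X-p$, which is present only for $\langle q,q\rangle$. Type (C) always occurs in case (Sp).

Each operation found returns the beads of $\kappa$, so its result is indeed balanced. $\square$

**Proposition 5.3.** *In case (O), and in case (Sp) with $t\ge2$, the test module with character $F^2\kappa$ satisfies the hypotheses of Corollary 3.3.*

*Proof.* We count links in $F^2\kappa=F\langle u\rangle+F\langle v\rangle$, using Lemmas 4.3 and 5.2.

*Case (O).* No constituent is balanced. Item (a′) contributes $0$ or $2$ links. If $u^+>u+p$, items (b′) and (c′) contribute none. Otherwise they give $\langle u,u^+\rangle$ and exactly one of $\langle u^+,u^+\rangle$ and $\langle u^+,v\rangle$, hence two links. So $F\langle u\rangle$ has an even number of links.

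The character $F\langle v\rangle$ contains $\langle u,v\rangle$ if $u>v+p$, and $\langle u,u\rangle$ otherwise. Its other constituents have no links. So the total is odd.

*Case (Sp).* Here $v=t-p$, $v^-=t-1-p$ and $u>v+p$. As $t\ge2$, the partition $[-p]$ does not occur, so no constituent is balanced. Item (a′) contributes $3$ links. Items (b′) and (c′) give either $[u]$ or $\langle u,u^+\rangle+\langle u^+,u^+\rangle$, hence $1$ or $3$ links. Finally
$$F\langle v\rangle=[v]+\langle u,v\rangle+\langle v,v^-\rangle+[v^-]$$
has $3$ links. The total is odd. $\square$

**Proposition 5.4.** *In case (GL), let $p\ge t+2$. For infinitely many $n$ there is a test module satisfying the hypotheses of Corollary 3.3. If $t=1$ and $p=2k+1$, one can take $n=k^2+3k+1$.*

*Proof.* There are $t$ marked runners. Call the other $p-t\ge2$ runners free. The empty partition has marked tops $a-p$, for $|a|<w$, and free tops $w-p,\dots,-w$.

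Add nonzero multiples of $p$, with sum zero, to the free tops. This gives a core $\bar\kappa$. Each of its free tops is at least $w$ or at most $-w-p$, and both kinds occur. Let $\kappa$ have the same marked tops, and free tops $-q-p$, where $q$ runs over the free tops of $\bar\kappa$. The pair $(\kappa,\bar\kappa)$ is balanced. In particular $|\kappa|=|\bar\kappa|$.

Let $u$ and $\bar u$ be the smallest positive tops of $\kappa$ and $\bar\kappa$. In both cores the next top below is $v=w-1-p$. By Lemma 4.3, for $n=|\kappa|+p$ there is a test module with the four constituents
$$(\langle u\rangle,\langle\bar u\rangle),\qquad(\langle u\rangle,\langle v\rangle),\qquad(\langle v\rangle,\langle\bar u\rangle),\qquad(\langle v\rangle,\langle v\rangle).$$

The last has a smaller sum of squares of beads than a balanced pair. So it is not balanced and has no links.

In each of the first three, the coordinates $-x_i,\bar x_j$ fail to be balanced in exactly two residue classes modulo $p$. These classes are distinct, because $-u$ lies on a free runner of $\bar\kappa$ with negative top, $\bar u$ lies on one with positive top, and $\pm v$ lie on marked runners. A link must move one coordinate in each of these classes, raising a coordinate $-x_i$ and lowering a coordinate $\bar x_j$. It must therefore undo both moves. This is a link with $j=p$, since $u,\bar u\ge w$ and $v+p=w-1\ge0$. So there are three links in all.

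For $t=1$, take the free tops $1,\dots,k$ and $-p-1,\dots,-p-k$. Then $\kappa=\bar\kappa$ is a rectangle of size $k(k+1)$, and $n=k^2+3k+1$. $\square$

**Theorem 5.5.** *Consider any of the three families of §1.2, except (Sp) with $t=1$. Let $p$ be an odd prime with $p\ge\operatorname{rank}V+2$. Then $H_*(K_n)$ has nonzero $p$-torsion for infinitely many $n$. Consequently, for all sufficiently large matrices, the Betti numbers of $I$ in characteristic $p$ differ from those in characteristic zero.*

*Proof.* In cases (O) and (Sp), the bound on $p$ gives $w<p/2$. Apply Proposition 5.3, choosing in case (O) cores with an even number of positive beads. In case (GL), apply Proposition 5.4. Now use Corollary 3.3 and Lemma 1.4. $\square$

In particular, inverting finitely many primes never makes the resolutions of [La] and [JPW] valid for all matrix sizes in any of these families.

**5.6 Comparison with earlier work.** Viewing determinantal syzygies as Lie algebra homology is a known method in characteristic zero; see Enright and Hunziker [EH]. Proposition 3.1 comes from [AK] and rests on H. H. Andersen's approach to Jantzen's sum formula. Lemma 4.3 is a calculation in blocks of weight two, whose decomposition numbers were determined by Richards [Ri].

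The new ingredients are the choice of test modules that avoid all the rational homology, and the parity count. For $Sp(2)$ our test module contains the balanced partition $[-p]$, which is why that case is excluded.

## §6 Applications: matching and chessboard complexes

We return to $t=1$. In case (O) we have $w=\frac12$, the window is empty, and the positive beads of a self-conjugate partition are the halves of its diagonal hook lengths. The number of these beads has the parity of the size of the partition. Since we allow the odd case, every admissible core $\kappa$ is balanced for $n=|\kappa|+2p$.

**Theorem 6.1.** *Let $p=2k+1$ be prime. Then $\widetilde H_d(\mathsf M_n;\mathbb Z)$ has an element of order $p$ for*
$$n=k^2+4k+2,\qquad d=\tfrac12k(k+3)-1.$$

*Proof.* Take the admissible core with upper tops $\frac12,\frac32,\dots,k-\frac12$. It is the $k\times k$ square, so $n=k^2+2p$. Here $u=\frac12$, $v=-\frac p2$ and $v^-=-p-\frac12$. By Lemma 4.3,
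$$F^2\kappa=\langle v,v^-\rangle+[v^-]+\langle u,u\rangle+\begin{cases}\langle u,u^+\rangle+\langle u^+,v\rangle&\text{if }k\ge2,\\ [u]+[v]&\text{if }k=1.\end{cases}$$
Let $T$ be the corresponding test module. By Proposition 5.3 and Corollary 3.3, $H^*(D(T))$ is finite and nonzero. It remains to find its degree.

The $i$-th term of $D(T)$ is $\operatorname{Hom}_L\big(T,\Lambda^i(\Lambda^2E)\otimes\Lambda^{n-2i}E\big)$. Its rank can be computed in characteristic zero. Let $\pi$ be the transpose of a constituent. By Littlewood's formula and Pieri's rule [Ma, I.5], its contribution is the number of partitions $\gamma$ of $2i$ such that

* $\pi/\gamma$ is a horizontal strip, and
* $\gamma_j=\gamma'_j+1$ for every $j$ up to the Durfee size of $\gamma$.

Such a $\gamma$ can exist only if $\pi_1\ge\pi'_1$. The last three constituents have their first row longer than their first column, so they contribute nothing. The transposes of the first two are
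$$\big(p+1,(k+2)^k\big)\qquad\text{and}\qquad\big(p+1,(k+1)^k,1^k\big).$$

For the first, the conditions force $\gamma=((k+2)^k,s)$ with $s=k$ or $s=k+2$. For the second, they force $\gamma=(h+1,(k+1)^{k-1},1^{h-k})$ with $h=2k$ or $h=2k+1$. In both cases the two sizes are $k^2+3k$ and $k^2+3k+2$.

So $D(T)$ is a complex $\mathcal O^2\to\mathcal O^2$ in degrees $i_0=\frac12k(k+3)$ and $i_0+1$. Its finite nonzero cohomology is the cokernel, in degree $i_0+1$. By the universal coefficient theorem, $H_{i_0}(K_n)$ has nonzero torsion. Now apply §1.5. $\square$

For $p=3,5,7,11,13$ we recover the pairs
$$(n,d)=(7,1),\ (14,4),\ (23,8),\ (47,19),\ (62,26)$$
of [Bo] and [Jo]. The first new case is an element of order $17$ in $\widetilde H_{43}(\mathsf M_{98};\mathbb Z)$.

**Theorem 6.2.** *Let $p=2k+1$ be prime.*

*(a) Let $\kappa$ be a self-conjugate $p$-core having, for each $a=1,\dots,k$, a diagonal hook length congruent to $\pm a$ modulo $p$. Then the integral homology of $\mathsf M_{|\kappa|+2p}$ has an element of order $p$.*

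*(b) The integral homology of the chessboard complex $\mathsf M_{n,n}$ has an element of order $p$ for $n=k^2+3k+1$, and for infinitely many other $n$.*

*(c) For all sufficiently large $r$, the Betti numbers of the quadratic Veronese embedding of $\mathbb P^r$, and those of the Segre embedding of $\mathbb P^r\times\mathbb P^r$, are different in characteristic $p$ and in characteristic zero.*

*Proof.* The cores in (a) are exactly the admissible ones for $t=1$, so Proposition 5.3 applies. Part (b) follows from Proposition 5.4. In both cases we conclude by Corollary 3.3 and §1.5. Part (c) is Theorem 5.5 for (O) and (GL) with $t=1$. $\square$
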